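\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hh}{\widehat{\mathfrak{h}}}
\newcommand{\Tw}{\mathcal{T}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\fus}{\mathbin{\dot\otimes}}
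\newcommand{\ton}{\vartheta_{\mathrm{on}}}
\newcommand{\tout}{\vartheta_{\mathrm{out}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ad}{Ad}

\title{Affine category O, fusion and projective functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kazhdan--Lusztig category of an affine Lie algebra at a negative level acts on the category $\mathcal O$ by fusion. Call a functor projective if it is a direct factor of the fusion with a tilting module. We prove an affine Bernstein--Gelfand theorem: the projective functors between two integral blocks are exactly the functors defined by singular Soergel bimodules. In particular, the indecomposable ones are classified by double cosets in the affine Weyl group, and a projective functor is determined by its action on the Grothendieck group. This holds in every type, at every negative integral level where the Kazhdan--Lusztig category is rigid.

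The proof has two parts. Using twisting functors, we resolve a fusion functor by Soergel functors. Using Lusztig's $a$-function, we show that the resolution has only one term. As an application, we prove a conjecture of Maksimau on the categorical action on the affine category $\mathcal O$ of $\mathfrak{gl}_N$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\fg$ be a simple complex Lie algebra with dual Coxeter number $h^\vee$ and let $\kappa$ be a negative integer. Let $O_\kappa$ be the integral part of the category $\mathcal O$ of the affine Lie algebra $\hg$ at level $\kappa-h^\vee$. It is a direct sum of blocks $O_\lambda$ labelled by antidominant weights $\lambda$. The Verma modules in $O_\lambda$ are the modules $\Delta(x\lambda)$, where $x$ runs over the affine Weyl group $W$ modulo the stabilizer $W_\lambda$ of $\lambda$. We write $T(x\lambda)$ for the corresponding tilting modules.

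For the Lie algebra $\fg$ itself, the direct factors of the functors $E\otimes\bullet$ with $\dim E<\infty$ are called projective functors. Bernstein and Gelfand \cite{BG} classified them and proved that they are determined by their action on the Grothendieck group. This reduces an isomorphism of functors to an identity of characters.

In the affine case, $E$ is replaced by an object $V$ of the Kazhdan--Lusztig category $\KL_\kappa\subset O_\kappa$, and the tensor product is replaced by the fusion product $V\fus\bullet$ of \cite{KL}. Functors of this kind define the categorical actions in \cite{VV} and \cite{RSVV}. The problem of extending the Bernstein--Gelfand theory to them goes back to Frenkel and Malikov \cite{FM1}, \cite{FM2}. The lack of such a theory is the obstacle met by Maksimau \cite{Mak}. There, an isomorphism of functors which is clear on Grothendieck groups is stated as a conjecture, and a version of it is proved on a subcategory.

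There is a second family of functors between the blocks. Each singular Soergel bimodule $B$ attached to $(W_\lambda,W_\mu)$ defines a functor $\theta_B\colon O_\lambda\to O_\mu$, which we call a \emph{Soergel functor}. The indecomposable ones are denoted by $\theta_p$, with $p\in W_\lambda\backslash W/W_\mu$. They are built from Fiebig's translation functors. These change the level, and their definition does not involve fusion. Our aim is to show that the two families coincide.

We say that a functor $O_\lambda\to O_\mu$ between blocks of $O_\kappa$ is \emph{projective} if it is a direct factor of $\pr_\mu(V\fus\bullet)$ for a tilting object $V$ of $\KL_\kappa$. We need one property of $\KL_\kappa$.

\medskip
\textbf{Assumption 1.} The fusion product of two tilting objects of $\KL_\kappa$ is a tilting object of $\KL_\kappa$.

\medskip
Fusion preserves Weyl flags, so this holds whenever $\KL_\kappa$ is rigid. By \cite{KL}, rigidity holds for all $\kappa<0$ in type $A$, for $-\kappa\geqslant3$ in type $D$, and for $-\kappa\geqslant14,20,32$ in types $E_6,E_7,E_8$. By \cite{L2}, it holds in the other types if $-\kappa$ is large enough. See \cite[Sec.~7]{Ta} for a summary, and \cite{McR} for recent work on rigidity for arbitrary $\fg$.

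Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that Assumption 1 holds. Let $O_\lambda$ and $O_\mu$ be two blocks of $O_\kappa$, regular or singular.

$(a)$ A functor $O_\lambda\to O_\mu$ is projective if and only if it is a Soergel functor.

$(b)$ The indecomposable projective functors $O_\lambda\to O_\mu$ are the functors $\theta_p$ with $p\in W_\lambda\backslash W/W_\mu$. We have $\theta_p\Delta(\lambda)\simeq T(p^+\mu)$, where $p^+$ is the longest element of $p$.

$(c)$ Two projective functors $F,G\colon O_\lambda\to O_\mu$ are isomorphic if and only if $[F\Delta(\lambda)]=[G\Delta(\lambda)]$ in the Grothendieck group.

$(d)$ Projective functors are exact. Their compositions and their left and right adjoints are projective.
\end{thm}

Assumption 1 is necessary for part $(a)$, see Remark \ref{rk:sharp}. The morphisms between the deformed functors are described in Proposition \ref{prop:nat}. Without the assumption we prove the following.

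\begin{thm}\label{thm:res}
Let $\kappa$ be any negative integer and let $V\in\KL_\kappa$ be a Weyl module or a tilting module. Then $V\fus\bullet$ is exact on $O_\kappa$. Each of its components between two regular blocks has a finite right resolution by Soergel functors.
\end{thm}

A Soergel bimodule does not depend on the level. Hence Theorem \ref{thm:main} allows us to compare fusion functors at different levels. For $\mathfrak{gl}_N$, let $F_k$ and $\overline F_k$ be the functors of the categorical actions at the levels $-N-e$ and $-N-e-1$. Let $\omega$ denote Fiebig's equivalences between blocks at these two levels, chosen as in \cite{Mak}, where they are denoted by $\theta$.

\begin{coro}\label{coro:Mak}
Conjecture 1.1 of \cite{Mak} is true: for each $e\geqslant2$, each $k$ and each parabolic type, we have $F_k\simeq\omega^{-1}\overline F_{k+1}\overline F_k\,\omega$ on the whole parabolic category $\mathcal O$.
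\end{coro}

This is the statement to which \cite{Mak} reduces the Koszul duality between the categorical action and Zuckerman functors.

Let us describe the strategy. Bernstein and Gelfand produce morphisms of functors from Harish-Chandra bimodules. We use such bimodules only for the finite dimensional Levi subalgebras of $\hg$. We deform the category and prove that fusion commutes with twisting functors away from a hyperplane. This gives an action of $W$ on the morphisms between our functors at the generic point. A computation for $\mathfrak{sl}_2$ shows that a $W$-invariant morphism has no poles if it has no poles on one Verma module. So a tilting resolution of the value of a functor on this Verma module extends to a resolution of the functor. This proves Theorem \ref{thm:res}.

Since $W$ has no longest element, such a resolution need not split. Assumption 1 implies that it splits on the tilting objects of $\KL_\kappa$. Each two-sided cell of $W$ is visible in $\KL_\kappa$, by a theorem of Lusztig and Xi, and this forces the resolution itself to split. We do not use any associativity constraint for the action on $O_\kappa$. This last step uses the action on $\KL_\kappa$, and we make no claim about non-integral blocks.

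Section \ref{sec:O} collects the facts that we need on the category $\mathcal O$ and on Soergel functors. In Section \ref{sec:fusion} we construct the deformed fusion functors. Section \ref{sec:adm} contains the main lemma on morphisms and the proof of Theorem \ref{thm:res}. In Section \ref{sec:class} we prove Theorem \ref{thm:main} and Corollary \ref{coro:Mak}.

We end with some comments on earlier work. Translation functors defined by fusion were introduced by Finkelberg and studied in \cite{FM1}. Fusion on the category $\mathcal O$ is studied in \cite{Y}, \cite{VV} and \cite{RSVV}. Stroppel \cite{St} classified the direct factors of compositions of Fiebig's wall-crossing functors on a regular block and described their morphisms. Section \ref{subs:Soergel} is a singular version of her results. Campbell and Dhillon \cite{CD} identified a dg-category of affine Harish-Chandra bimodules with an affine Hecke category. They leave the relation with fusion and the theory of projective functors to an announced sequel. For modular and quantum relatives of our theorem see \cite{BR}, \cite{Lo} and \cite{Vu}. The reduction to primes of height one comes from \cite{AJS} and \cite{F2}. The action of $W$ on generic morphisms is a form of the dynamical Weyl group of \cite{EV}. The use of Kostant's theorem in Lemma \ref{lem:main} and the length argument in Section \ref{subs:proof} are adapted from \cite{BG}.

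\section{The category $O$}\label{sec:O}

\subsection{Affine weights}

Let $\fh\subset\fg$ be a Cartan subalgebra and let $P$ be the weight lattice. Set $\hg=\fg[t^{\pm1}]\oplus\CC c\oplus\CC d$ and $\hh=\fh\oplus\CC c\oplus\CC d$. Omitting $d$, we get the subalgebras $\hg'$ and $\hh'$. Let $\Pi$ be the set of simple reflections of $W$, and let $W_0\subset W$ be the finite Weyl group, with longest element $w_0$. For $s\in\Pi$ we have a simple root $\alpha_s$ and an $\mathfrak{sl}_2$-triple $(e_s,h_s,f_s)$. The coroot of a real root $\beta$ is denoted by $h_\beta$. Let $\rho\in\hh^*$ be given by $\rho(h_s)=1$ and $\rho(d)=0$.

Each proper subset $I\subset\Pi$ gives a finite group $W_I$ and a decomposition $\hg'=\fu_I^-\oplus\fl_I\oplus\fu_I$. Here $\fl_I$ is a finite dimensional reductive Lie algebra with Cartan subalgebra $\hh'$. We write $\fq_I=\fl_I\oplus\fu_I$, $\fl_s=\fl_{\{s\}}$ and $\fn^-=\fu^-_\emptyset$. For an $\fl_I$-module $M_0$, let $\Ind M_0$ be the $\hg'$-module induced from $\fq_I$.

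For $\xi\in\hh^*$ let $\overline\xi$ be its restriction to $\fh$. The invariant form is given by $(\xi,\xi)=|\overline\xi|^2+2\xi(c)\xi(d)$. For a negative integer $\kappa$ set
$$
P_\kappa=\{\xi\in\hh^*;~\overline\xi\in P,~\xi(c)=\kappa,~(\xi,\xi)=0\}.
$$
The last condition only normalizes the action of $d$. The set $P_\kappa$ is $W$-stable, and $\xi\mapsto\overline\xi$ is a bijection $P_\kappa\to P$. For $\nu\in P$ let $\xi\dotplus\nu\in P_\kappa$ be the element with restriction $\overline\xi+\nu$. Each $W$-orbit contains a unique \emph{antidominant} weight $\lambda$, i.e., a weight with $\lambda(h_s)\leqslant0$ for all $s$. Its stabilizer $W_\lambda$ is of the form $W_I$. We call $\lambda$ \emph{regular} if $W_\lambda=1$.

The letters $\lambda,\mu$ always denote antidominant weights, possibly for different values of $\kappa$. We also fix a regular antidominant weight $o$, for some value of $\kappa$.

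\begin{lem}\label{lem:length}
Let $\lambda,\mu\in P_\kappa$. The number $|\overline{x\mu}-\overline\lambda|$ depends only on the double coset $W_\lambda xW_\mu$. It is strictly increasing for the Bruhat order on double cosets.
\end{lem}
\begin{proof}
The square of this number is $-2(x\mu,\lambda)$. Suppose that $x<s_\beta x$ with $\beta>0$. Then $s_\beta x\mu=x\mu+n\beta$ with $n\geqslant0$, so the square increases by $-2n(\beta,\lambda)\geqslant0$. If the increment is zero, then $x^{-1}s_\beta x\in W_\mu$ or $s_\beta\in W_\lambda$, and the double coset does not change.
\end{proof}

\subsection{The deformed category $O$}\label{subs:def}

Let $S$ be the symmetric algebra of $\hh$ and let $R$ be its localization at the ideal generated by $\hh$. Let $\fm$ be the maximal ideal of $R$ and let $K$ be its field of fractions. The group $W$ acts on $S$, $R$ and $K$. Denote the inclusion $\hh\subset R$ by $\tau$ and set $\tau_\beta=\tau(h_\beta)$, $\tau_s=\tau(h_s)$. The letter $A$ denotes a localization $R_\fp$ or its residue field. We omit $A$ from the notation if $A=R/\fm=\CC$.

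A \emph{weight module} over $A$ is a $\hg\otimes A$-module $M=\bigoplus_{\eta\in\hh^*}M_\eta$ such that $h\in\hh$ acts on $M_\eta$ by $(\eta-\rho+\tau)(h)$. We say that the vectors of $M_\eta$ have \emph{parameter} $\eta$. Let $\Delta_A(\xi)$ be the Verma module generated by a vector with parameter $\xi$. Let $O^\Delta_{\lambda,A}$ be the category of weight modules with a finite filtration by the modules $\Delta_A(\xi)$, $\xi\in W\lambda$. Let $O_{\lambda,A}$ be the category of their quotients. The direct sums over all antidominant $\lambda\in P_\kappa$ are denoted by $O^\Delta_{\kappa,A}$ and $O_{\kappa,A}$.

We use the following standard facts, see \cite{KK}, \cite{F1}, \cite[Sec.~2]{F2}, \cite[Sec.~3]{SVV} and \cite[Sec.~2]{RSVV}.
\begin{itemize}
\item[(O1)] The category $O_{\lambda,A}$ is the union of its truncations, which are highest weight categories over $A$ with finitely many standard objects. Their projective generators and the endomorphism algebras of these generators are compatible with base change.
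\item[(O2)] The indecomposable tilting module $T_R(\xi)$ has a local endomorphism ring and specializes to $T(\xi)$. The morphisms between two tilting modules form a free $R$-module. Each object of $O^\Delta_{\lambda,R}$ has a finite right resolution by tilting modules.
\item[(O3)] Each Verma module in $O_\lambda$ has finite length. Its socle is the simple module $\Delta(\lambda)$, which occurs in it with multiplicity one.
\item[(O4)] Let $\mathbf k$ be the residue field of $R_\fp$. The parameter of a singular vector in $\Delta_{\mathbf k}(\xi)$ is conjugate to $\xi$ under the group generated by the $s_\beta$ with $\tau_\beta\in\fp$. If $\beta>0$, $\tau_\beta\in\fp$ and $\xi(h_\beta)>0$, then $\Delta_{\mathbf k}(s_\beta\xi)$ embeds in $\Delta_{\mathbf k}(\xi)$.
\end{itemize}

A \emph{deformed functor} $O_\lambda\to O_\mu$ is an exact $R$-linear functor $F\colon O^\Delta_{\lambda,R}\to O^\Delta_{\mu,R}$. It extends to a right exact functor $O_{\lambda,A}\to O_{\mu,A}$ for each $A$ by the formula
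$$
M\mapsto F(Q)\otimes_{\End(Q)}\Hom(Q,M),
$$
where $Q$ is a projective generator over $R$ of a large truncation. The extension commutes with base change. It is exact on $O^\Delta_{\lambda,A}$, because $F$ takes a finite projective resolution of $\Delta_R(\xi)$ to a bounded exact complex of free $R$-modules. Morphisms, compositions and adjunctions of deformed functors extend in the same way. We use the same letter for a deformed functor and for its extensions.

\subsection{Translation functors and the functor $\VV$}

The next statement is due to Fiebig, see \cite{F1}, \cite[Sec.~2--3]{F2} and also \cite[Sec.~4]{SVV}.

\begin{prop}\label{prop:Fiebig}
$(a)$ The action on Verma modules identifies the center of $O_{\lambda,R}$ with
$$
Z_\lambda=\Big\{(z_\xi)\in\prod_{\xi\in W\lambda}R;~z_\xi\equiv z_{s_\beta\xi}\bmod\tau_\beta\text{ for each real root }\beta\Big\}.
$$

$(b)$ There is an exact functor $\VV$ from $O_{\lambda,R}$ to $Z_\lambda$-modules which is fully faithful on $O^\Delta_{\lambda,R}$. We have $\VV\Delta_R(\xi)\simeq R$, where $z$ acts by $z_\xi$. For $M\in O_\lambda$ we have $\dim\VV M=[M:\Delta(\lambda)]$.

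$(c)$ Suppose that $W_\lambda\subset W_\mu$ and $(\lambda-\mu)(c)>0$. Let $L$ be the integrable highest weight module with extremal weight $\lambda-\mu$. Then $\tout=\pr_\lambda(L\otimes\bullet)$ is a deformed functor $O_\mu\to O_\lambda$. It has a biadjoint deformed functor $\ton$. Under $\VV$, the functors $\ton$ and $\tout$ become the restriction and the induction for $Z_\mu\subset Z_\lambda$.
\qed
\end{prop}

We call $\ton$ and $\tout$ \emph{translation functors}. Being biadjoint, they are exact over each $A$ and they preserve tilting modules. If $L^*$ is the restricted dual of $L$, then for $M$ and $N$ in the appropriate blocks we have
\begin{equation}\label{eq:univ-transl}
\begin{aligned}
\Hom(\tout M,N)&=\Hom_{\hg}(L\otimes M,N),\\
\Hom(\ton M,N)&=\Hom_{\hg}(L^*\otimes M,N).
\end{aligned}
\end{equation}

Set $S^\lambda=S^{W_\lambda}$. There is a homomorphism $S^\lambda\to Z_\lambda$ that takes $b$ to the tuple whose $x\lambda$-component is $x(b)$. Thus $\VV M$ is an $(R,S^\lambda)$-bimodule. The homomorphisms $S^\lambda\to K$ attached to different weights $x\lambda$ are different. Hence $\VV$ remains fully faithful on $O^\Delta_{\lambda,R}$ as a functor to bimodules. We also have the Leray--Hirsch isomorphism $Z_o\simeq Z_\lambda\otimes_{S^\lambda}S$.

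For large $n$, Proposition \ref{prop:Fiebig} $(c)$ applies to the pairs $(\lambda,n\lambda)$ and $(o,n\lambda)$. Passing through $O_{n\lambda}$, we get compositions of translation functors $\pi_\lambda\colon O_o\to O_\lambda$ and $\iota_\lambda\colon O_\lambda\to O_o$ such that
\begin{equation}\label{eq:pi-iota}
\VV\pi_\lambda M\simeq\VV M,\qquad\VV\iota_\lambda M\simeq\VV M\otimes_{S^\lambda}S,\qquad\pi_\lambda\iota_\lambda\simeq\mathrm{Id}^{\oplus|W_\lambda|}.
\end{equation}

\subsection{Soergel functors}\label{subs:Soergel}

We grade $S$ so that $\hh$ has degree $2$. A \emph{singular Soergel bimodule} for $(\lambda,\mu)$ is a graded $(S^\lambda,S^\mu)$-bimodule which is a direct factor of a finite sum of shifted restrictions of the bimodules $S\otimes_{S^{s_1}}\cdots\otimes_{S^{s_n}}S$. The representation $\hh$ of $W$ is reflection faithful, so \cite{S2} and \cite{Wi} apply. Up to shift, the indecomposable bimodules are the $B_p$ with $p\in W_\lambda\backslash W/W_\mu$. Moreover, $S\otimes_{S^\lambda}B_p\otimes_{S^\mu}S$ is a shift of the indecomposable Soergel bimodule $B_{p^+}$. We write $\Hom(B,B')$ for the space of bimodule morphisms of all degrees.

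For each singular Soergel bimodule $B$ there is a deformed functor $\theta_B\colon O_\lambda\to O_\mu$, functorial in $B$, such that
$$
\VV\theta_BM\simeq\VV M\otimes_{S^\lambda}B.
$$
Indeed, by (\ref{eq:pi-iota}) the restrictions above are realized by compositions of translation functors, and $\VV$ is fully faithful. We call the $\theta_B$ \emph{Soergel functors} and we set $\theta_p=\theta_{B_p}$. They are exact over each $A$ and are closed under composition. By flat base change along $x\colon S^\lambda\to R$ we have
\begin{equation}\label{eq:hom-Verma}
\Hom(\theta_B\Delta_R(x\lambda),\theta_{B'}\Delta_R(x\lambda))\simeq R\otimes_{S^\lambda}\Hom(B,B').
\end{equation}

\begin{lem}\label{lem:Soergel}
The following statements hold over $R$ and over $\CC$.

$(a)$ We have $\theta_p\Delta(\lambda)\simeq T(p^+\mu)$.

$(b)$ An endomorphism of $\theta_p$ is invertible if its value on $\Delta(\lambda)$ is invertible. In particular, the ring $\End(\theta_p)$ is local.

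$(c)$ Direct factors and adjoints of Soergel functors are Soergel functors.

$(d)$ A Soergel functor is determined by the class of its value on $\Delta(\lambda)$.
\end{lem}
\begin{proof}
The module $\Delta_R(\lambda)$ is tilting, hence so is $\theta_p\Delta_R(\lambda)$. Its highest parameter is $p^+\mu$. Its endomorphism ring is local because the graded bimodule $S\otimes_{S^\lambda}B_p$ is indecomposable. This proves $(a)$.

By Nakayama's lemma, it is enough to prove $(b)$ over $\CC$. Let $\phi$ be invertible on $\Delta(\lambda)$. By (O3), the inclusion $\Delta(\lambda)\subset\Delta(\xi)$ is inverted by $\VV$, hence also by $\VV\theta_p$. Thus $\VV$ kills the kernel of $\phi_{\Delta(\xi)}$. This kernel is a submodule of a module with a Verma flag, so it is zero by (O3). Hence $\phi$ is invertible on Verma modules, then on modules with a Verma flag, and then on all modules by right exactness.

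Part $(c)$ follows from $(b)$ and the Krull--Schmidt theorem, since an adjoint of $\theta_p$ is a direct factor of a composition of translation functors. Part $(d)$ holds because the classes $[T(p^+\mu)]$ are linearly independent.
\end{proof}

\begin{prop}\label{prop:nat}
The space of morphisms of deformed functors $\theta_B\to\theta_{B'}$ is $Z_\lambda\otimes_{S^\lambda}\Hom(B,B')$.
\end{prop}
\begin{proof}
By (O2) and (\ref{eq:hom-Verma}) for $x=1$, the graded $S^\lambda$-module $\Hom(B,B')$ is free. Let $(\phi_i)$ be a homogeneous basis and let $\phi\colon\theta_B\to\theta_{B'}$ be a morphism. By (\ref{eq:hom-Verma}), the value of $\phi$ on $\Delta_R(\xi)$ is $\sum_iz_{i,\xi}\phi_i$ for unique elements $z_{i,\xi}\in R$. These values determine $\phi$, because $O_{\lambda,K}$ is semisimple. It remains to check that $(z_{i,\xi})_\xi\in Z_\lambda$.

Suppose that $\beta>0$ and $\xi(h_\beta)>0$. Let $\mathbf k$ be the residue field at $(\tau_\beta)$. The morphism $\psi=\phi-\sum_iz_{i,\xi}\phi_i$ vanishes on $\Delta_{\mathbf k}(\xi)$. By (O4) and the exactness of $\theta_{B'}$ over $\mathbf k$, it vanishes on $\Delta_{\mathbf k}(s_\beta\xi)$. Thus its value on $\Delta_R(s_\beta\xi)$ is divisible by $\tau_\beta$. This means that $z_{i,s_\beta\xi}\equiv z_{i,\xi}$ modulo $\tau_\beta$.
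\end{proof}

\subsection{The Kazhdan--Lusztig category}

Let $\KL_\kappa\subset O_\kappa$ be the subcategory of modules that are locally finite over $\fg$. For a dominant weight $\nu\in P$, let $E(\nu)$ be the simple $\fg$-module with highest weight $\nu$ and let $\WW(\nu)$ be the \emph{Weyl module} induced from it. The Weyl modules are the standard objects of a highest weight structure on $\KL_\kappa$ for the dominance order \cite{KL}. The indecomposable tilting objects of $\KL_\kappa$ are denoted by $\TT(\nu)$. To distinguish them from the tilting objects of $O_\kappa$, we call their direct sums \emph{$\KL$-tilting}.

\begin{lem}\label{lem:KL-tilt}
Soergel functors preserve $\KL$-tilting modules.
\end{lem}
\begin{proof}
It is enough to consider translation functors. By (\ref{eq:univ-transl}), the modules $\tout M$ and $\ton M$ are quotients of $L\otimes M$ and $L^*\otimes M$. So both functors preserve local finiteness over $\fg$. The functor $\tout$ preserves Weyl flags by the tensor identity, and it commutes with the duality. Hence it also preserves dual Weyl flags. The same follows for its biadjoint $\ton$ from the $\Ext^1$-criteria for these flags.
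\end{proof}

Let $\WW_o\in O_o$ be the Weyl module with parameter $w_0o$. It is simple and $\KL$-tilting. Let ${}^0W$ be the set of $x\in W$ that are minimal in $W_0x$. For $x\in W$ consider the endofunctor $\theta_x$ of $O_o$. The class of the $\KL$-tilting module $\theta_x\WW_o$ is the image of a Kazhdan--Lusztig basis element in the antispherical module. So Soergel's character formula \cite{S1} can be stated as follows.

\begin{prop}\label{prop:antispherical}
We have $\theta_x\WW_o=0$ if $x\notin{}^0W$. The modules $\theta_x\WW_o$ with $x\in{}^0W$ are indecomposable and pairwise non-isomorphic.
\qed
\end{prop}

\section{The fusion functors}\label{sec:fusion}

In this section $V\in\KL_\kappa$ is a Weyl module or a $\KL$-tilting module. Let $C\subset R$ be the localization of $\CC[\tau(c)]$ at the origin. The group $W$ acts trivially on $C$. We fix a lift of $V$ to a $\hg'\otimes C$-module $V_C$ of level $\kappa-h^\vee+\tau(c)$ which has a finite filtration by Weyl modules over $C$. For a $\KL$-tilting module, we take the corresponding tilting object of the parabolic category $\mathcal O$ over $C$, see \cite[Sec.~3]{SVV} and \cite[Sec.~2]{RSVV}. Let $\nu_1,\dots,\nu_m$ be the highest weights in this filtration. We abbreviate $V\otimes M=V_C\otimes_CM$.

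\subsection{The Lie algebra $\Gamma$}

Let $\Gamma=\fg[t^{\pm1},(t-1)^{-1}]\oplus\CC c$ be the central extension defined by the sum of the residues at $0$ and $1$. It contains $\hg'$. For $M\in O_{\kappa,A}$, the algebra $\Gamma$ acts on $V\otimes M$ through the Laurent expansion at $1$ on the first factor and the expansion at $0$ on the second one. The element $c$ acts by the common level. The subalgebra $\hg'$ acts on the factor $V_C$ through $\fg[[t-1]]$, with $c$ acting by zero. For this action all $e_s$ and $f_s$ are locally nilpotent and $\fh$ is semisimple. Hence $V_C$ is a direct sum of finite dimensional simple $\fl_I$-modules.

By the residue theorem, the expansion at $\infty$ embeds $\Gamma$ in the completion $\fg((t^{-1}))\oplus\CC c$ of $\hg'$. Thus for $N\in O_{\kappa,A}$ the algebra $\Gamma$ acts on the product of the weight spaces $\overline N=\prod_\eta N_\eta$. Let $\Gamma_I\subset\Gamma$ be the preimage of the closure of $\fu_I^-$. We have $\Gamma=\Gamma_I\oplus\fq_I$.

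\begin{lem}\label{lem:free}
There is a finite dimensional $\fl_I$-submodule $E\subset V_C$, with the same $\fh$-character as $\bigoplus_rE(\nu_r)$, such that for each $M\in O_{\kappa,A}$ of the form $\Ind M_0$ the action gives a bijection
$$
U(\Gamma_I)\otimes E\otimes M_0\to V\otimes M.
$$
\end{lem}
\begin{proof}
By complete reducibility, we can lift the top $E(\nu_r)$ of each subquotient of the filtration to an $\fl_I$-submodule of $V_C$. Let $E$ be the sum of these lifts. It is enough to prove the statement for a Weyl module. Taking principal parts at $1$ and at $0$ gives a bijection
$$
\Gamma/\fq_I\to\big(\fg((t-1))/\fg[[t-1]]\big)\oplus\big(\hg'/\fq_I\big).
$$
By the PBW theorem, the $\Gamma$-module $V\otimes M$ is therefore induced from the $\fq_I$-module $E\otimes M_0$. Now use $\Gamma=\Gamma_I\oplus\fq_I$.
\end{proof}

\subsection{The deformed fusion product}

The construction below follows \cite{KL}; compare \cite{Y}, and \cite{RSVV} for $\mathfrak{gl}_N$. All morphisms are assumed to be $A$-linear.

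\begin{prop}\label{prop:fusion}
There is an exact $R$-linear endofunctor $F_V$ of $O^\Delta_{\kappa,R}$ such that for each $A$ and all $M,N\in O_{\kappa,A}$ we have a natural isomorphism
\begin{equation}\label{eq:univ-fus}
\Hom(F_VM,N)\simeq\Hom_\Gamma(V\otimes M,\overline N).
\end{equation}
Moreover, with $E$ as in Lemma \ref{lem:free}, we have
\begin{equation}\label{eq:class}
[F_V\Delta_R(\xi)]=\sum_{\nu\in P}\dim E_\nu\,[\Delta_R(\xi\dotplus\nu)].
\end{equation}
\end{prop}
\begin{proof}
Let $M\in O^\Delta_{\kappa,R}$ and $X=V\otimes M$. By Lemma \ref{lem:free} and induction on a Verma flag, $X$ is free over $U(\Gamma_\emptyset)\otimes R$ on finitely many $\fh$-weight vectors.

For $n\in\ZZ$, let $\Gamma^n\subset\Gamma$ be the space of elements whose expansion at $\infty$ has only terms of height $\leqslant-n$. Let $X^n$ be the span of the vectors $\gamma_1\cdots\gamma_rx$ with $x\in X$, $\gamma_i\in\Gamma^{n_i}$, $n_i\geqslant1$ and $\sum n_i\geqslant n$. In particular $X^n=X$ for $n\leqslant0$. Induction on $r$ shows that $\Gamma^{n'}X^n\subset X^{n+n'}$ for all $n'\in\ZZ$. Hence $\Gamma$ acts continuously on $\widehat X=\varprojlim X/X^n$. By freeness, $X/X^n$ is free of finite rank over $R$, it is an exact functor of $M$, and
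$$
\operatorname{gr}\widehat X\simeq U(\fn^-)\otimes X/X^1.
$$

The Sugawara operator $L_0$ is the sum of an element of $U(\fh)\otimes R$ and of a series of multiples of products $y_{-\gamma}y_\gamma$ of root vectors, with $\gamma>0$. Such a product maps $\widehat X$ to the step of the filtration given by the height of $\gamma$. So $L_0$ converges on $\widehat X$ and preserves the filtration. Set $D=-L_0-|\overline\rho|^2/2\kappa$. We have $[D,y]=[d,y]$ on $\widehat X$ for $y\in\hg'$. Indeed, the continuous dual of $\widehat X$ is a smooth module, where the usual computation applies.

On $\Delta_R(\xi)_\eta$ with $\xi\in P_\kappa$, the operator $D$ acts by an element of $\eta(d)+\fm$, because $(\xi,\xi)=0$. Hence each $N\in O_{\kappa,A}$ has the following property.
\begin{itemize}
\item[$(*)$] The space $N_\eta$ is killed by a product of operators $D-a$ with $a\in\eta(d)+\fm$.
\end{itemize}
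On $X/X^1$ the operator $L_0$ acts by its Cartan part. So $\hh'$ and $D$ act on $\operatorname{gr}\widehat X$ as on a finite direct sum of modules $\Delta_R(\xi)$ with $\xi\in P_\kappa$. Polynomials as in $(*)$ for different values of $\eta(d)$ are comaximal in $R[D]$. Decomposing each $X/X^n$, we get $\widehat X=\prod_\eta\widehat X_\eta$, where $\hh'$ acts on $\widehat X_\eta$ by $\eta-\rho+\tau$ and $(*)$ holds.

Set $F_VM=\bigoplus_\eta\widehat X_\eta$ and let $d$ act so that this is a weight module. It is free over $U(\fn^-)\otimes R$ on finitely many vectors with parameters in $P_\kappa$. Hence it has a Verma flag. The functor $F_V$ is exact and (\ref{eq:class}) holds.

The weights of $N$ are bounded above. Thus each $\Gamma$-morphism $X\to\overline N$ extends continuously to $\widehat X$. The extension commutes with $D$, so it maps $\widehat X_\eta$ to $N_\eta$ by $(*)$. Conversely, a morphism $F_VM\to N$ extends to the products of the weight spaces, and the extension commutes with $\Gamma$ by continuity. This proves (\ref{eq:univ-fus}) for the modules $A\otimes_RM$. The general case follows by taking a projective presentation, see (O1).
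\end{proof}

Over $\CC$, the right hand side of (\ref{eq:univ-fus}) is dual to the space of coinvariants of $V$, $M$ and the dual of $N$, placed at $1$, $0$ and $\infty$. So (\ref{eq:univ-fus}) is the universal property of the fusion product, and we have $F_VM=V\fus M$. If $M\in\KL_\kappa$, then the universal map $V\otimes M\to\overline{F_VM}$ lands in the completion of the largest $\fg$-locally finite submodule of $F_VM$. Hence this submodule is $F_VM$, and we recover the product of \cite{KL}.

\section{Admissible functors}\label{sec:adm}

\subsection{Levi subalgebras}

Fix a proper subset $I\subset\Pi$. For a $W_I$-orbit $\Omega\subset P_\kappa$, let $O^\Delta_{\Omega,A}(\fl_I)$ be the category of weight $\fl_I\otimes A$-modules with a finite filtration by the Verma modules $\Delta^I_A(\xi)$, $\xi\in\Omega$. The simple roots of $\fl_I$ are linearly independent on $\hh'$. So these modules have a unique action of $d$ for which all parameters are congruent to $\Omega$ modulo the root lattice of $\fl_I$. Let $\Coind M_0$ be the sum of the weight spaces of the module coinduced from $\fl_I\oplus\fu_I^-$.

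We say that a prime $\fp\subset R$ is \emph{$I$-generic} if $\tau_\beta\in\fp$ only for roots $\beta$ of $\fl_I$.

\begin{lem}\label{lem:Levi}
Let $A=R_\fp$, where $\fp$ is $I$-generic. Then $\Ind\simeq\Coind$, and this functor is an equivalence $\bigoplus_{\Omega\subset W\lambda}O^\Delta_{\Omega,A}(\fl_I)\to O^\Delta_{\lambda,A}$.
\end{lem}
\begin{proof}
The functor $M\mapsto M/\fu_I^-M$ is exact on $O^\Delta_{\lambda,A}$ and is a left inverse of $\Ind$. It is enough to show that the natural map $M\to\Coind(M/\fu_I^-M)$ is invertible. By exactness and Nakayama's lemma, we may suppose that $M$ is a Verma module over the residue field. Both sides have the same character. By (O4), each singular vector of $M$ lies in the $\fl_I$-submodule generated by the highest vector. The map is injective on this submodule, so it is injective.
\end{proof}

Thus a deformed functor $F$ gives, over such a ring $A$, a functor $F_I$ between categories of $\fl_I$-modules. For $I=\emptyset$ the lemma says that each object of $O^\Delta_{\lambda,A}$ is a direct sum of Verma modules.

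\subsection{Twisting functors}

We recall Arkhipov's twisting functors, see \cite{AS}. Fix $s\in\Pi$ and write $e=e_s$, $f=f_s$ and $\dot s=\exp(e)\exp(-f)\exp(e)$. Let $\fk$ be one of the Lie algebras $\hg$, $\Gamma$, or $\fl_I$ with $s\in I$. The operator $\operatorname{ad}f$ is locally nilpotent on $\fk$, so each $\fk$-module $X$ has an Ore localization $X_f$. We only consider modules on which $f$ is injective, and we set $X^\sharp=X_f/X$. This is an exact functor on such modules. If $X$ is also an $R$-module, let $\Tw_sX$ be the space $X^\sharp$ on which $y\in\fk$ acts by $\Ad(\dot s)(y)$ and $a\in R$ acts by $s(a)$.

Let $Y$ be a module which is integrable for $(e,h_s,f)$. Then $f$ is bijective on $Y\otimes X_f$ and locally nilpotent on $Y\otimes X^\sharp$. Hence $(Y\otimes X)_f=Y\otimes X_f$ and $(Y\otimes X)^\sharp=Y\otimes X^\sharp$. The action of $\dot s$ on $Y$ gives a natural isomorphism
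\begin{equation}\label{eq:twist-tensor}
Y\otimes\Tw_sX\simeq\Tw_s(Y\otimes X),
\end{equation}
which is compatible with tensor products in $Y$. Taking $Y=U(\fu_I^-)$, we see that $\Tw_s$ commutes with $\Ind$ if $s\in I$.

Let $v$ be the generator of $\Delta_A(\xi)$, where $A=R_\fp$. For $n\geqslant1$ we have $ef^{-n}v=-n(\xi(h_s)+\tau_s+n)f^{-n-1}v$. Therefore
\begin{equation}\label{eq:twist-Verma}
\Tw_s\Delta_A(\xi)\simeq\Delta_{s(A)}(s\xi)\qquad\text{if }\tau_s\notin\fp\text{ or }\xi(h_s)\geqslant0.
\end{equation}

Let $\mathcal C^+$ (resp.\ $\mathcal C^-$) be the category of all weight $\fl_s\otimes A$-modules with integral parameters on which $e$ (resp.\ $f$) is locally nilpotent.

\begin{lem}\label{lem:twist}
Let $A=R_\fp$ with $\tau_s\notin\fp$.

$(a)$ The functor $X\mapsto X^\sharp$ is an equivalence $\mathcal C^+\to\mathcal C^-$. The same holds if we add $d$ to $\fl_s$.

$(b)$ The functor $\Tw_s$ is an equivalence $O^\Delta_{\lambda,A}\to O^\Delta_{\lambda,s(A)}$.
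\end{lem}
\begin{proof}
The operators $h_s+n$, $n\in\ZZ$, are invertible on all our modules. So each object of $\mathcal C^+$ is of the form $\CC[f]\otimes\ker e$, and each object of $\mathcal C^-$ is of the form $\CC[e]\otimes\ker f$. In this way both categories are equivalent to the category of weight modules over the Cartan subalgebra. The operator $f^{-1}$ identifies $\ker e\subset X$ with $\ker f\subset X^\sharp$. This proves $(a)$.

An extension of the action on $X$ to $\hg$ is a morphism $\hg\otimes X\to X$ in $\mathcal C^+$ that satisfies certain identities. The functor $\sharp$ commutes with tensor products by integrable modules. By $(a)$, it therefore gives an equivalence between the abelian categories of $\hg$-modules that lie in $\mathcal C^+$ and in $\mathcal C^-$. Now $(b)$ follows from (\ref{eq:twist-Verma}).
\end{proof}

\subsection{Fusion and translation functors are admissible}

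\begin{df}\label{df:adm}
An \emph{admissible functor} is a deformed functor $F\colon O_\lambda\to O_\mu$ together with isomorphisms $a_s\colon F\Tw_s\to\Tw_sF$ over $K$, for $s\in\Pi$, such that the following conditions hold.
\begin{itemize}
\item[(A1)] If $\tau_s\notin\fp$, then $a_s$ restricts to an isomorphism $F\Tw_sM\to\Tw_sFM$ for each $M\in O^\Delta_{\lambda,R_\fp}$.
\item[(A2)] Let $I\subset\Pi$ be a proper subset, $\Omega\subset W\lambda$ a $W_I$-orbit and $\fp$ an $I$-generic prime. Then there are a finite dimensional $\fl_I$-module $E$, semisimple over $\hh'$ with integral weights, and morphisms of functors on $O^\Delta_{\Omega,R_\fp}(\fl_I)$
$$
F_I\xrightarrow{\ i\ }E\otimes\bullet\xrightarrow{\ j\ }F_I,\qquad ji=1,
$$
which over $K$ intertwine $a_s$ with the isomorphism (\ref{eq:twist-tensor}) for each $s\in I$.
\end{itemize}
A morphism between admissible functors is \emph{invariant} if it commutes with all the $a_s$.
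\end{df}

The image of an invariant idempotent is admissible. A composition $GF$ of admissible functors is also admissible. To see (A2), note that on $\Omega$ the functor $G_IF_I$ is a finite sum $\bigoplus_{\Omega'}G_I\pr_{\Omega'}F_I$. It is thus a direct factor of $\bigoplus_{\Omega'}E_{\Omega'}\otimes E\otimes\bullet$, where $E_{\Omega'}$ is the module attached to $G$ and $\Omega'$.

\begin{prop}\label{prop:adm}
The functors $\ton$, $\tout$ and the components $\pr_\mu F_V\colon O_\lambda\to O_\mu$ are admissible.
\end{prop}
\begin{proof}
Let $F$ be one of these functors. By (\ref{eq:univ-transl}) and (\ref{eq:univ-fus}) we have
$$
\Hom(FM,N)=\Hom_\fk(Y\otimes M,\overline N),
$$
where $(\fk,Y)$ is $(\hg,L^*)$, $(\hg,L)$ or $(\Gamma,V_C)$. In the first two cases we add $d$ to the Levi subalgebras throughout this proof, and the morphisms take values in $N$.

First, we construct $a_s$. Let $A=R_\fp$ with $\tau_s\notin\fp$, and let $M$, $N$ have Verma flags over $A$. The algebra $\fk$ acts on the products of weight spaces $\overline{N_f}$ and $\overline{N^\sharp}$ by the same rule as on $\overline N$. The operator $f$ is bijective on $\overline{N_f}$. Thus for $X\in\mathcal C^+$ each $\fl_s$-morphism $\phi\colon X\to\overline N$ extends uniquely to $X_f\to\overline{N_f}$ and induces a morphism $\phi^\sharp\colon X^\sharp\to\overline{N^\sharp}$. Write $N=\bigoplus_rN[r]$, where $r$ runs over the classes of parameters modulo $\ZZ\alpha_s$. A morphism $\phi$ is the same as an arbitrary family of morphisms $X\to N[r]$, and similarly for $\phi^\sharp$. So $\phi\mapsto\phi^\sharp$ is bijective by Lemma \ref{lem:twist} $(a)$.

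Take $X=Y\otimes M$. The map $\phi$ commutes with $\fk$ if and only if the $\fl_s$-morphism
$$
\delta\phi\colon\fk\otimes X\to\overline N,\qquad\gamma\otimes x\mapsto\gamma\phi(x)-\phi(\gamma x)
$$
is zero. By the uniqueness of the extension to the localization, we have $(\delta\phi)^\sharp=\delta(\phi^\sharp)$. Hence $\phi$ commutes with $\fk$ if and only if $\phi^\sharp$ does.

The isomorphism (\ref{eq:twist-tensor}) commutes with $\fk$ also for $\fk=\Gamma$. Indeed, $\Ad(\dot s)$ is compatible with the expansions at $0$ and $1$, and at $1$ it is implemented by the action of $\dot s$ on $V_C$. Moreover, $s$ acts trivially on $C$. Twisting by $\dot s$, we get natural bijections
$$
\Hom(\Tw_sFM,\Tw_sN)\simeq\Hom(FM,N)\simeq\Hom(F\Tw_sM,\Tw_sN).
$$
By Lemma \ref{lem:twist} $(b)$ and the Yoneda lemma, they define an isomorphism $a_s$ over $A$. The construction commutes with the base change to $K$. This proves (A1).

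Now let $\fp$ be $I$-generic. By Lemma \ref{lem:Levi}, we can write $M=\Ind M_0$ and $N=\Coind N_0$. Let $M_0$ belong to the orbit $\Omega$. We claim that for a suitable finite dimensional $\fl_I$-submodule $E\subset Y$, the restriction to $E\otimes M_0$ followed by the projection to $N_0$ is a bijection
\begin{equation}\label{eq:restriction}
\Hom_\fk(Y\otimes M,\overline N)\to\Hom_{\fl_I}(E\otimes M_0,N_0).
\end{equation}
Suppose that $\fk=\Gamma$. We have $\overline N=\Hom_\CC(U(\fu_I),\overline{N_0})$ and $\Gamma=\fu_I\oplus\fl_I\oplus\Gamma_I$. So the $\Gamma$-module $\overline N$ is coinduced from the $(\fl_I\oplus\Gamma_I)$-module $\overline{N_0}$, on which $\Gamma_I$ acts by zero. The claim follows from Lemma \ref{lem:free}. Suppose that $\fk=\hg$. Then $Y\otimes M=\Ind(Y\otimes M_0)$, so the left hand side is $\Hom_{\fl_I}(Y\otimes M_0,N_0)$. The module $Y$ is a direct sum of finite dimensional $\fl_I$-modules. Only finitely many of them contribute, because the modules $F\Delta_R(\xi)$, $\xi\in\Omega$, have finite Verma flags. We take their sum for $E$.

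By (\ref{eq:restriction}), the module $F_IM_0$ is the sum of the components of $E\otimes M_0$ that belong to the $W_I$-orbits in $W\mu$. Let $i$ and $j$ be the inclusion and the projection. For $s\in I$, the map (\ref{eq:restriction}) commutes with $\phi\mapsto\phi^\sharp$ and with $\dot s$, and $\Tw_s$ preserves the decomposition into orbits. This proves (A2).
\end{proof}

\subsection{The main lemma about morphisms of functors}

\begin{lem}\label{lem:main}
Let $F,G\colon O_o\to O_\mu$ be admissible functors. Each morphism $F\Delta_R(o)\to G\Delta_R(o)$ extends uniquely to an invariant morphism $F\to G$.
\end{lem}
\begin{proof}
The category $O_{o,K}$ is semisimple. Hence the space of morphisms $F\to G$ over $K$ is
$$
\mathcal N=\prod_{\xi\in Wo}\mathcal N_\xi,\qquad\mathcal N_\xi=\Hom(F\Delta_K(\xi),G\Delta_K(\xi)).
$$
For $\phi\in\mathcal N$ and $s\in\Pi$, define $s(\phi)\in\mathcal N$ by $s(\phi)_{\Tw_sM}=a_s^{-1}\Tw_s(\phi_M)a_s$. This operator is semilinear over $K$ and maps $\mathcal N_\xi$ to $\mathcal N_{s\xi}$. A morphism is invariant if and only if it is fixed by all these operators.

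\emph{Step 1. The operators $s$ define an action of $W$.} Each Coxeter relation lies in a finite subgroup $W_I$. Fix $I$ and a $W_I$-orbit $\Omega$. Apply (A2) with $\fp=0$ to get $(E,i,j)$ for $F$ and $(E',i',j')$ for $G$. The map $\phi\mapsto i'\phi j$ embeds $\prod_{\xi\in\Omega}\mathcal N_\xi$ in the space $\mathcal N'$ of morphisms $E\otimes\bullet\to E'\otimes\bullet$ on $O^\Delta_{\Omega,K}(\fl_I)$. It commutes with the operators $s\in I$, which are defined on $\mathcal N'$ by means of (\ref{eq:twist-tensor}).

Set $H=(\Hom_\CC(E,E')\otimes U(\fl_I))^{\fl_I}$. An element of $H$ defines a morphism $E\otimes X\to E'\otimes X$ for every $\fl_I$-module $X$. It commutes with localization and it is fixed by $\dot s$. So its image in $\mathcal N'$ is fixed by each $s\in I$.

Recall that $U(\fl_I)$ surjects onto the space of ad-finite endomorphisms of any Verma module. This is the positive answer to Kostant's problem for Verma modules, see \cite[7.25]{J}. Taking invariants, we see that the map
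\begin{equation}\label{eq:Kostant}
A\otimes H\to\Hom_{\fl_I}(E\otimes\Delta^I_A(\xi),E'\otimes\Delta^I_A(\xi))
\end{equation}
is surjective if $A$ is a field. Hence $\mathcal N'$ is spanned by the elements $a1_\xi u$, where $a\in K$, $u\in H$ and $1_\xi$ is the projection to the $\xi$-component. We have $s(a1_\xi u)=s(a)1_{s\xi}u$. So the relations of $W_I$ hold.

Since $o$ is regular, each $\phi_o\in\mathcal N_o$ now extends uniquely to a $W$-invariant element $\phi\in\mathcal N$, given by $\phi_{xo}=x(\phi_o)$. Suppose that $\phi_o$ is defined over $R$. We say that $\phi$ is \emph{regular} on $M\in O^\Delta_{o,R_\fp}$ if it maps $FM$ to $GM$. The ring $R$ is normal and the weight spaces of our modules are free. So it remains to prove that $\phi$ is regular on all of $O^\Delta_{o,R_\fp}$ for each prime $\fp$ of height one.

\emph{Step 2. Let $A=R_{(\tau_s)}$ and $\Omega=\{\xi,s\xi\}$. If $\phi$ is regular on $\Delta_A(\xi)$, then it is regular on $\Ind M_0$ for each $M_0\in O^\Delta_{\Omega,A}(\fl_s)$.} Apply (A2) with $I=\{s\}$ and $\fp=(\tau_s)$, and set $\psi=i'\phi j$. The ring $A$ is a discrete valuation ring. The reduction of the right hand side of (\ref{eq:Kostant}) embeds in the corresponding space over the residue field. So (\ref{eq:Kostant}) is also surjective over $A$, by Nakayama's lemma. Thus $\psi_\xi=\sum_rb_ru_r$ with $b_r\in A$ and $u_r\in H$. By invariance, $\psi_{s\xi}=\sum_rs(b_r)u_r$.

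Set $n=\xi(h_s)$. This integer is not zero because $o$ is regular. The Casimir element $(h_s+1)^2+4f_se_s$ acts on the two Verma modules of $\Omega$ by $(\tau_s+n)^2$ and $(\tau_s-n)^2$. The difference of these values is $4n\tau_s$, and we have $b_r\equiv s(b_r)$ modulo $\tau_s$. Hence there is a central element $z_r\in U(\fl_s)\otimes A$ that acts on them by $b_r$ and $s(b_r)$. We get
$$
\psi=\sum_ru_r\circ(1_E\otimes z_r).
$$
The right hand side is defined over $A$ on each $M_0$. So the same is true for $\phi=j'\psi i$.

\emph{Step 3. End of the proof.} Suppose that $\phi_\xi$ is defined over $R$. Then $\phi_{s\xi}$ is regular at $(\tau_s)$ by Step 2. It is regular at the other primes of height one by (A1) and (\ref{eq:twist-Verma}). By induction, all the $\phi_\xi$ are defined over $R$.

Let $\fp$ have height one. If $\fp$ contains no $\tau_\beta$, then each object of $O^\Delta_{o,R_\fp}$ is a direct sum of Verma modules, and we are done. Otherwise $\fp=(\tau_\beta)$ for a positive real root $\beta$, and we use induction on the height of $\beta$. If $\beta$ is simple, we apply Step 2 and Lemma \ref{lem:Levi}. If not, we choose $s$ such that $s\beta$ is positive of smaller height. Then $\tau_s\notin\fp$. By (A1) and Lemma \ref{lem:twist} $(b)$, the regularity of $\phi$ at $s(\fp)$ implies its regularity at $\fp$.
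\end{proof}

\subsection{Resolutions by Soergel functors}

A morphism between tilting modules is called \emph{radical} if none of its components between indecomposable direct factors is invertible.

\begin{prop}\label{prop:resolution}
Let $G$ be an admissible endofunctor of $O_o$. There is a complex of deformed functors
\begin{equation}\label{eq:resolution}
0\to G\to\Theta^0\to\cdots\to\Theta^n\to0,
\end{equation}
where the $\Theta^i$ are Soergel functors, which is exact on each object of $O^\Delta_{o,R}$ and on each object of $O_o$. It can be chosen so that either $n=0$, or $\Theta^n\ne0$ and the map $\Theta^{n-1}\Delta_R(o)\to\Theta^n\Delta_R(o)$ is radical. The functor $G$ is exact on $O_o$.
\end{prop}
\begin{proof}
Choose a tilting resolution $0\to G\Delta_R(o)\to T^0\to\cdots\to T^n\to0$. After removing contractible direct factors, we may suppose that $n=0$, or that $T^n\ne0$ and the last map is radical. By Lemma \ref{lem:Soergel} $(a)$, each $T^i$ is a direct factor of $\Theta\Delta_R(o)$, where $\Theta$ is a sum of compositions of translation functors. The functor $\Theta$ is admissible. By Lemma \ref{lem:main}, the projection to $T^i$ extends to an invariant idempotent of $\Theta$. Its image $\Theta^i$ is admissible, and it is a Soergel functor by Lemma \ref{lem:Soergel} $(c)$. Applying Lemma \ref{lem:main} again, we extend the resolution to a complex (\ref{eq:resolution}) with invariant differentials. Denote its value on $M$ by $\mathcal K(M)$.

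Let us show that $\mathcal K(\Delta_R(xo))$ is exact, by induction on the length of $x$. This is true for $x=1$. Otherwise set $\xi=xo$ and choose $s$ with $sx<x$, so that $\xi(h_s)>0$. We have $\Tw_s\Delta_R(\xi)\simeq\Delta_R(s\xi)$ by (\ref{eq:twist-Verma}). For each admissible functor $F$, the map $a_s$ restricts to an isomorphism
$$
F\Tw_s\Delta_R(\xi)\simeq\Tw_sF\Delta_R(\xi).
$$
Indeed, both sides have free weight spaces of finite rank, so we can check this at the primes of height one. Away from $(\tau_s)$ it is (A1). At $(\tau_s)$, condition (A2) shows that $a_s$ is induced from a direct factor of the isomorphism (\ref{eq:twist-tensor}), which is defined over $R_{(\tau_s)}$.

Set $\mathcal K=\mathcal K(\Delta_R(\xi))$. We get $\Tw_s\mathcal K\simeq\mathcal K(\Delta_R(s\xi))$, and this complex is exact by induction. Hence the map from $\mathcal K$ to its localization at $f_s$ is a quasi-isomorphism. So $f_s$ acts bijectively on the cohomology of $\mathcal K$. The weights of the cohomology are bounded above, so it is zero.

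It follows that (\ref{eq:resolution}) is exact on $O^\Delta_{o,R}$. A bounded exact complex of free $R$-modules stays exact after base change. So (\ref{eq:resolution}) is also exact on $O^\Delta_o$.

For $M\in O_o$ let $H^i(M)$ be the cohomology of $\Theta^0M\to\cdots\to\Theta^nM$. The $\Theta^i$ are exact, so we have long exact sequences. Choose an exact sequence $0\to M'\to Q\to M\to0$ with $Q\in O_o^\Delta$. For $i>0$ the module $H^i(M)$ embeds in $H^{i+1}(M')$. By descending induction, $H^i=0$ for all $i>0$. Thus $H^0$ is exact. The morphism $G\to H^0$ is invertible on $O^\Delta_o$, hence on $O_o$ by right exactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Let $F\colon O_\lambda\to O_\mu$ be a component of $F_V$. The functor $G=\iota_\mu F\pi_\lambda$ is admissible by Proposition \ref{prop:adm}. By (\ref{eq:pi-iota}) we have
\begin{equation}\label{eq:back}
\pi_\mu G\iota_\lambda\simeq F^{\oplus|W_\lambda||W_\mu|}.
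\end{equation}
Now both statements follow from Proposition \ref{prop:resolution}.
\end{proof}

\section{The classification of projective functors}\label{sec:class}

\subsection{Cells and the Kazhdan--Lusztig category}

We take the bimodules $B_x$, $x\in W$, to be self-dual and we write $B_xB_y=B_x\otimes_SB_y$. The shift $\langle k\rangle$ raises the degrees by $k$. By \cite{EW}, the classes of the $B_x$ form the Kazhdan--Lusztig basis. Moreover, $\Hom(B_x,B_y)$ lives in non-negative degrees, and its part of degree zero is $\CC$ for $x=y$ and is zero otherwise.

Lusztig's number $a(u)$ is the largest $k$ such that $B_u\langle-k\rangle$ is a direct factor of some product $B_xB_y$. It is finite. The multiplicity of $B_u\langle-a(u)\rangle$ in $B_xB_y$ is the coefficient of $t_u$ in the product $t_xt_y$ in the asymptotic ring, see \cite{L1}.

\begin{lem}\label{lem:cells}
For each $w\in W$ there are $x,u\in{}^0W$ such that $B_u\langle-a(u)\rangle$ is a direct factor of $B_xB_w$.
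\end{lem}
\begin{proof}
By \cite{LX}, the two-sided cell of $w$ contains an element $y\in{}^0W$. Since $y$ and $w$ are in the same two-sided cell, we have $t_yt_{y'}t_w\ne0$ for some $y'$, see \cite[II, Sec.~3.1]{L1}. Hence there are $x$ and $u$ such that $t_x$ occurs in $t_yt_{y'}$ and $t_u$ occurs in $t_xt_w$. The elements $y$, $x$, $u$ lie in the same right cell. So they have the same left descent set, and $x,u\in{}^0W$.
\end{proof}

\begin{lem}\label{lem:detect}
Let $\partial\colon\theta_B\to\theta_{B'}$ be a morphism of deformed Soergel endofunctors of $O_o$. Suppose that $B'\ne0$ and that the value of $\partial$ on $\Delta_R(o)$ is radical. Then there is a $\KL$-tilting module $M\in O_o$ such that $\partial_M$ is not a split surjection.
\end{lem}
\begin{proof}
Composing with a projection, we may suppose that $B'=B_w$. Grading shifts do not change the functors, so we may suppose that $B=\bigoplus_rB_{y_r}$. Choose $x$ and $u$ as in Lemma \ref{lem:cells}. We show that $M=\theta_x\WW_o$ has the required property.

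By Proposition \ref{prop:nat}, each component of $\partial$ has the form $\partial_r=\sum_iz_i\phi_i$, where $z_i\in Z_o$ and $(\phi_i)$ is a homogeneous basis of $\Hom(B_{y_r},B_w)$. All the $\phi_i$ have positive degree, except for the identity in the case $y_r=w$. Let $z$ be the coefficient of the identity. We have $z_o\in\fm$, because the value of $\partial$ on $\Delta_R(o)$ is radical. The congruences in the definition of $Z_o$ give $z_\xi\in\fm$ for all $\xi$.

Now evaluate $\partial_r$ on $\theta_x\Delta_R(o)$. By (\ref{eq:hom-Verma}), we get an element of $R\otimes_S\Hom(B_xB_{y_r},B_xB_w)$. We expand such elements in series of homogeneous components. Each $z_i$ acts on $\theta_x\Delta_R(o)$ by an element of $R\otimes_S\End(B_x)$, whose components have non-negative degrees. The action of $z$ is not invertible, as we see on a Verma quotient. So its component of degree zero vanishes. We conclude that the value of $\partial_r$ on $\theta_x\Delta_R(o)$ has only components of positive degree.

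Write $B_xB=\bigoplus_nB_{u_n}\langle k_n\rangle$. Compose $\partial\theta_x$ with the projection of $B_xB_w$ to a direct factor $B_u\langle-a(u)\rangle$. We get morphisms of functors $\psi_n\colon\theta_{u_n}\to\theta_u$. If $\partial_M$ is a split surjection, then so is the map $\bigoplus_n\theta_{u_n}\WW_o\to\theta_u\WW_o$. By Proposition \ref{prop:antispherical}, there is then an index $n$ such that $u_n=u$ and $\psi_n$ is invertible on $\WW_o$.

We have $k_n\geqslant-a(u)$ by the definition of $a(u)$. A map $B_u\langle k_n\rangle\to B_u\langle-a(u)\rangle$ of degree $l>0$ is an endomorphism of $B_u$ of degree $l+k_n+a(u)>0$. Thus $\psi_n$ is not invertible on $\Delta_R(o)$, and it lies in the maximal ideal of the local ring $\End(\theta_u)$. This ideal is the kernel of the surjective homomorphism
$$
\End(\theta_u)\to\End(\theta_u\WW_o)/\mathrm{rad}=\CC.
$$
So $\psi_n$ is not invertible on $\WW_o$. This is a contradiction.
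\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subs:proof}

In this section we suppose that Assumption 1 holds and that $\lambda,\mu\in P_\kappa$.

\begin{thm}\label{thm:is-Soergel}
Let $V\in\KL_\kappa$ be $\KL$-tilting. Then the deformed functor $F=\pr_\mu F_V\colon O_\lambda\to O_\mu$ is a Soergel functor.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:resolution} to the admissible functor $G=\iota_\mu F\pi_\lambda$. Let $M\in O_o$ be $\KL$-tilting. By Assumption 1 and Lemma \ref{lem:KL-tilt}, all terms of the exact complex
$$
0\to GM\to\Theta^0M\to\cdots\to\Theta^nM\to0
$$
are $\KL$-tilting. There are no higher extensions between them in the Kazhdan--Lusztig category, so the complex splits. If $n>0$, this contradicts Lemma \ref{lem:detect} for the last differential. Hence $n=0$ and $G\simeq\Theta^0$. By (\ref{eq:back}) and Lemma \ref{lem:Soergel} $(c)$, the functor $F$ is a Soergel functor.
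\end{proof}

\begin{prop}\label{prop:occurs}
Let $p=W_\lambda xW_\mu$ and let $\nu$ be the dominant weight in the $W_0$-orbit of $\overline{x\mu}-\overline\lambda$. Then $\theta_p$ is a direct factor of $\pr_\mu(\TT(\nu)\fus\bullet)$.
\end{prop}
\begin{proof}
Denote the last functor by $F$. It is a Soergel functor by Theorem \ref{thm:is-Soergel}. By (\ref{eq:class}), the module $\Delta(x\mu)$ occurs in a Verma flag of $F\Delta(\lambda)$. So it occurs in $T(q^+\mu)$ for some direct factor $\theta_q$ of $F$. This implies $p\leqslant q$. The module $\Delta(q^+\mu)$ also occurs in $F\Delta(\lambda)$. The Weyl factors of $\TT(\nu)$ have highest weights $\leqslant\nu$, so (\ref{eq:class}) gives
$$
|\overline{q^+\mu}-\overline\lambda|\leqslant|\nu|=|\overline{x\mu}-\overline\lambda|.
$$
By Lemma \ref{lem:length} we have $p=q$.
\end{proof}

Theorem \ref{thm:is-Soergel}, Proposition \ref{prop:occurs} and Lemma \ref{lem:Soergel} $(c)$ give part $(a)$ of Theorem \ref{thm:main}. Parts $(b)$, $(c)$ and $(d)$ follow from $(a)$ and the properties of Soergel functors in Section \ref{subs:Soergel}. This completes the proof.

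\begin{rk}\label{rk:sharp}
By Lemma \ref{lem:KL-tilt}, part $(a)$ of Theorem \ref{thm:main} implies Assumption 1. The same lemma shows that $V\fus\bullet$ can be a sum of Soergel functors only if $V=V\fus\WW(0)$ is $\KL$-tilting.

For example, let $\fg=\mathfrak{sl}_2$ and $\kappa=-e$ with $e\geqslant2$. Consider the component of the fusion from a regular block to itself. For $V=\TT(2e-2)$ it is $\theta_{s_0}\oplus\theta_{s_1}$. For $V=\WW(2e-2)$ it is an exact functor whose class in $\ZZ W$ is $1+s_0+s_1$. This is not the class of a Soergel functor. So the resolution in Theorem \ref{thm:res} does not split in general.
\end{rk}

\subsection{The case of $\mathfrak{gl}_N$}

\begin{proof}[Proof of Corollary \ref{coro:Mak}]
The functors on a parabolic category are restrictions of the functors on the non-parabolic one, so we consider only the latter. We may suppose that $N\geqslant2$.

The affinization of $\mathfrak{gl}_N$ is generated by $d$, the affinization of $\mathfrak{sl}_N$ and a Heisenberg algebra, which acts at a non-zero level. Thus each block consists of the modules $M\otimes\mathcal F$, where $\mathcal F$ is a fixed Fock module and $M$ runs over a block $O_\lambda$ for $\fg=\mathfrak{sl}_N$. Here $\kappa=-e$ or $\kappa=-e-1$. The spaces of coinvariants factor accordingly. The functors $F_k$ and $\overline F_k$ are components of the fusion with the Weyl module of the vector representation \cite{RSVV}. On the factor $M$ they are therefore components of $\WW(\varpi_1)\fus\bullet$. This Weyl module is $\KL$-tilting because $\varpi_1$ is minuscule. Assumption 1 holds in type $A$. So on each block $F_k$, $\overline F_k$ and $\overline F_{k+1}$ are Soergel functors, by Theorem \ref{thm:main}.

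The equivalence $\omega$ of \cite[Thm.~11]{F2} is obtained by identifying the images of the functors $\VV$ for the two blocks. In \cite{Mak} this identification also rescales the deformation parameters, which does not change the isomorphism class of a graded bimodule. Hence $\omega^{-1}\overline F_{k+1}\overline F_k\,\omega$ is a Soergel functor on each block. It acts on the Grothendieck group in the same way as $F_k$, by \cite[Sec.~2.13]{Mak}. The two functors are isomorphic by Lemma \ref{lem:Soergel} $(d)$.
\end{proof}

\end{document}
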